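# Bipartite matching requires monotone circuits of size $2^{\Omega(n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that monotone circuits for perfect matching in bipartite graphs with $n$ vertices per side have size $2^{\Omega(n)}$. This is optimal up to the constant in the exponent. It improves the bound $2^{n^{1/3-o(1)}}$ of Cavalar, Göös, Riazanov, Sofronova and Sokolov, and the later bound $2^{\Omega(\sqrt n)}$ of Rao. Our bound holds even for subgraphs of a fixed explicit graph of bounded degree. It therefore gives a function in $\mathsf P$ whose monotone circuit complexity is exponential in its number of variables.

## 1. Introduction

A monotone circuit has fan-in-two gates $\wedge,\vee$, and its inputs are variables or constants. Its size is its number of nodes. The function $\mathrm{Match}_n$ decides whether a subgraph of $K_{n,n}$ has a perfect matching.

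**Previous results.** Dynamic programming over subsets gives monotone circuits of size $O(n2^n)$ for $\mathrm{Match}_n$. The lower bounds are as follows, Rao's being the best previous one that we know of.

| Source | Lower bound |
|---|---|
| Razborov, 1985 [Raz] | $n^{\Omega(\log n)}$ |
| Cavalar, Göös, Riazanov, Sofronova and Sokolov, 2025 [CGRSS] | $2^{n^{1/3-o(1)}}$ |
| Rao, 2026 [Rao] | $2^{\Omega(\sqrt n)}$ |
| **This paper** | $2^{\Omega(n)}$ |

For monotone *formulas*, a bound of $2^{\Omega(n)}$ was proved by Raz and Wigderson [RW].

For any explicit function of $\nu$ variables, the largest known monotone circuit lower bounds had the form $2^{\nu^{1/2\pm o(1)}}$ [CKR]. Proving a bound of $2^{\Omega(\nu)}$ is listed as open in [CGRSS]. This too was known for formulas [PR].

**New results.**

**Theorem 1.** *There is a constant $\eta>0$ such that, for every large $n$, one can construct in polynomial time a graph $G_n\subseteq K_{n,n}$ of maximum degree at most $1/\eta$ with the following property. Suppose a monotone circuit in the edge variables of $G_n$ accepts every subgraph that has a perfect matching, and rejects every subgraph whose matchings all have at most $(1-\eta)n$ edges. Then it has size at least $2^{\eta n}$.*

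**Corollary 2.**

1. *$\mathrm{Match}_n$ has monotone circuit complexity $2^{\Theta(n)}$.*
2. *There is a monotone function in $\mathsf P$ on $\nu$ variables with monotone circuit complexity $2^{\Theta(\nu)}$.*
3. *Detecting an $(n+1)$-clique in a $2n$-vertex graph has monotone circuit complexity $2^{\Theta(n)}$.*

*Proof.* For (1), set the edges outside $G_n$ to zero. For (2), note that $G_n$ has $O(n)$ edges. For (3), set all edges inside each half of the vertex set to one. By König's theorem the resulting function is $X\mapsto\neg\mathrm{Match}_n(\neg X)$, so the dual circuit computes $\mathrm{Match}_n$. DNFs give the upper bounds in (2) and (3). ∎

Our constant $\eta$ is very small. In particular, Theorem 1 does not subsume the bounds of [Rao] for large gaps between matching sizes.

**Outline of the proof.** Our positive inputs are described by tables, one for each pigeon and each hole of an expander. A negative input points to one cell in each table.

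For each node of the circuit, we look at the tables it accepts through a sparse random mask. The probability that the masked view looks acceptable is a function of the contents of the pointed cells. We write this function as a nonnegative combination of subcubes. The node is *live* if some subcube of noticeable weight is locally consistent with housing the pigeons.

The output is live, and input nodes that reject the negative input are not. The main step shows that liveness passes from a gate to a child with no loss in the weight threshold. It combines a signed measure for the pigeonhole principle with a hypercontractive inequality applied to a fresh mask. The argument tolerates a constant-factor loss per table, which is why tables of constant length suffice.

**Sources of ideas.**

- Tables, pointers, and a walk down the circuit after discarding exceptional inputs come from lifting [RM, GGKS].
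- Approximation by nonnegative combinations of subcubes comes from [GLMWZ, KMR], where the gadgets have growing size.
- A closely related induction over constant-size blocks, driven by a one-block variance bound, appears in the PSD-rank lower bound of [Ope].
- Our use of masks with hypercontractivity is inspired by [LWZ].
- The signed measure is a truncated likelihood ratio in the spirit of [BHK+], analysed by an expander closure argument as in [AR].

The only substantial result that we use without proof is the construction of lossless expanders.

## 2. The hard instances

### 2.1 The expander

We use the following theorem of [CRVW]; see also [Gol]. There are constants $d_0\ge2$ and $\mu_0\in(0,1]$ such that, for every large $N$, one can construct in time $\mathrm{poly}(N)$ a bipartite multigraph with these properties:

- It has $N$ left vertices, each of degree $d_0$, and at most $N/4$ right vertices.
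- Every set $V$ of at most $\mu_0N$ left vertices has at least $\frac34d_0|V|$ neighbours.

Random graphs also have these properties, so the construction is needed only for explicitness.

For such a set $V$, at least $d_0|V|/2\ge|V|$ right vertices receive exactly one edge from $V$. Merge parallel edges, delete isolated vertices, and split each right vertex into as few vertices of degree at most $d:=4d_0$ as possible. The splitting adds at most $N/4$ vertices.

We obtain a simple bipartite graph between a set $\mathcal P$ of $N$ *pigeons* and a set $\mathcal H$ of at most $N/2$ *holes*, with all degrees in $[1,d]$. Write $\Gamma(\cdot)$ for neighbourhoods. For $V\subseteq\mathcal P$, let $\partial V$ be the set of holes with exactly one neighbour in $V$. With $r=\lfloor\mu_0N/2\rfloor$,
$$|\partial V|\ge|V|\qquad\text{whenever }|V|\le2r.\tag{1}$$

Put $\ell=|\mathcal P|+|\mathcal H|$. Identify $\mathcal P\cup\mathcal H$ with $[\ell]$ so that **all pigeons precede all holes**.

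### 2.2 Parameters

Let
$$k=\lfloor r/(200d^2)\rfloor,\qquad K=(2d^d)^\ell\ge 8^\ell .$$
There is a constant $\kappa\in(0,1]$, depending only on $d$ and $\mu_0$, such that $k\ge\kappa\ell$ for all large $N$. For an integer constant $m\ge d\ge 8$, put
$$M=m^{20},\quad M'=m^{120},\quad q=m^{121},\quad \alpha=m^{-\kappa/8},\quad s=\kappa/1000,\quad \varepsilon=m^{-k/2}.$$
Choose $m$ large enough, independently of $N$, that
$$16\alpha q^s\le1,\qquad \alpha^{-\ell}\le\varepsilon^{-1/4},\qquad \varepsilon^{s/4}\le K^{-5}.\tag{2}$$
This is possible because $\alpha q^s=m^{-\kappa/250}$ and $\varepsilon^{s/4}\le (m^{-\kappa s/8})^\ell$. The middle inequality holds because $k\ge\kappa\ell$.

### 2.3 Positive and negative inputs

Let $L=\mathcal P\times[M']$ and $R=\mathcal H\times[M]\times\mathbb Z_q$. The graph $\mathcal G$ joins $(p,c)\in L$ to $(h,j,y)\in R$ whenever $h\in\Gamma(p)$. It has $O(N)$ vertices and bounded degree.

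**Positive inputs.** Each $i\in[\ell]$ has a table $a_i$ with $m_i$ *cells* over an alphabet $\Lambda_i$:
$$m_p=M',\quad \Lambda_p=\Gamma(p)\times[M]\quad(p\in\mathcal P);\qquad m_h=M,\quad\Lambda_h=\mathbb Z_q\quad(h\in\mathcal H).$$
All alphabets have size at most $q$. We call $a=(a_1,\dots,a_\ell)$ a *filling*.

Fix injections $\iota_h:\Gamma(h)\times[M']\to\mathbb Z_q$. For a filling $a$, define
$$\pi_a(p,c)=\bigl(h,\ j,\ a_h(j)+\iota_h(p,c)\bigr),\qquad\text{where }(h,j)=a_p(c).$$
The map $\pi_a:L\to R$ is injective. We identify it with a matching in $\mathcal G$ that covers $L$.

**Negative inputs.** A *pointer* $x=(x_1,\dots,x_\ell)$ consists of $x_p=c_p\in[M']$ for each pigeon and $x_h=(c_h,y_h)\in[M]\times\mathbb Z_q$ for each hole. Cell $c_i$ of table $i$ is the *pointed* cell. Put
$$S_x=\{(p,c_p):p\in\mathcal P\},\qquad T_x=\{(h,c_h,y_h):h\in\mathcal H\}.$$
Let $Y_x$ be $\mathcal G$ with all edges between $S_x$ and $R\setminus T_x$ removed. Every matching in $Y_x$ misses at least $N/2$ vertices of $S_x$.

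**Theorem 3.** *Every monotone circuit that accepts all $\pi_a$ and rejects all $Y_x$ has size greater than $\varepsilon^{-1/4}=2^{\Omega(N)}$.*

*Proof of Theorem 1 from Theorem 3.* For $Y\subseteq\mathcal G$, let $Y^*$ consist of $Y$, a disjoint copy of $Y$ on $L'\cup R'$, and the edges $vv'$ for $v\in R$. This graph is bipartite with sides $L\cup R'$ and $R\cup L'$.

The graph $\pi_a^*$ has a perfect matching: take both copies of $\pi_a$, and the edge $vv'$ for each uncovered $v\in R$. Every matching in $Y_x^*$ still misses at least $N/2$ vertices of $S_x$.

Given $n$, take $N=\lfloor n/(M'+Mq)\rfloor$. Let $G_n$ be $\mathcal G^*$ padded with isolated edges, which we treat as always present. Substituting variables and constants according to $Y\mapsto Y^*$ turns a circuit as in Theorem 1 into one as in Theorem 3, provided $\eta$ is a small enough constant. ∎

### 2.4 States

Index $i$ has a set $\Sigma_i$ of *states*. Given $x$, a state $b\in\Sigma_i$ prescribes a value $v_i(b)\in\Lambda_i$ for the pointed cell:
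$$\Sigma_p=\Gamma(p)\times[M],\quad v_p(b)=b;\qquad\qquad \Sigma_h=\Gamma(h),\quad v_h(b)=y_h-\iota_h(b,c_b).$$
Since pigeons come first, $v_i$ depends only on $x_1,\dots,x_i$. A filling $a$ *has state* $z\in\prod_i\Sigma_i$ if $a_i(c_i)=v_i(z_i)$ for all $i$.

Let $\mathcal Z=\prod_{h\in\mathcal H}\Gamma(h)$. An element $\zeta\in\mathcal Z$ *houses* a pigeon $p$ if $\zeta_h=p$ for some $h$. Given $x$, define a state $z(\zeta)$ as follows.

- For a hole $h$, put $z_h=\zeta_h$.
- For a pigeon $p$, put $z_p=(h,c_h)$, where $h$ is the first hole with $\zeta_h=p$. If there is no such hole, use the first hole of $\Gamma(p)$.

Each $z_i(\zeta)$ depends on at most $d$ coordinates of $\zeta$. Substituting into the definition of $\pi_a$ gives:
$$\text{if $\zeta$ houses $p$ and $a$ has state $z(\zeta)$, then }\pi_a(p,c_p)\in T_x.\tag{3}$$

## 3. A signed measure for the pigeonhole principle

In this section expectations are over uniform $\zeta\in\mathcal Z$. A function or set is a *$t$-junta* if it depends on at most $t$ coordinates. Define
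$$\psi_p(\zeta)=-\prod_{h\in\Gamma(p)}\bigl(1-|\Gamma(h)|\,\mathbf 1[\zeta_h=p]\bigr),\qquad w_U=\prod_{p\in U}(1+\psi_p),$$
and the linear functional
$$\lambda(f)=\sum_{V\subseteq\mathcal P,\ |V|\le r}\mathbb E\Bigl[f\prod_{p\in V}\psi_p\Bigr].$$
A set $E\subseteq\mathcal Z$ is *null* if $w_U$ vanishes on $E$ for some $U\subseteq\mathcal P$ with $|U|\le r/2$.

**Lemma 4.**

(a) *$\lambda(1)=1$, and $|\lambda(f)|\le K\|f\|_\infty$ for every $f$.*

(b) *If some pigeon is housed by no $\zeta\in E$, then $E$ is null.*

(c) *If $f$ is an $r/2$-junta that vanishes outside a null set, then $\lambda(f)=0$.*

(d) *If $E$ is a non-null $t$-junta and $(d+1)t\le r$, then there is a $(d+1)t$-junta $E^+\subseteq E$ with $|\lambda(\mathbf 1_{E^+})|\ge1/K$.*

*Proof.* Let $I\subseteq\mathcal H$ with $|I|\le r$. Call $V\subseteq\mathcal P$ *$I$-enclosed* if $|V|\le r$ and $\partial V\subseteq I$. The union $V$ of two $I$-enclosed sets satisfies $|V|\le2r$ and $\partial V\subseteq I$, so (1) gives $|V|\le|I|\le r$. Hence there is an $I$-enclosed set $\mathrm{cl}(I)$ containing all the others, and $|\mathrm{cl}(I)|\le|I|$.

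Let $f$ depend only on the coordinates in $I$. If $h\in\partial V\setminus I$, then $\zeta_h$ occurs in exactly one factor of $f\prod_{p\in V}\psi_p$, and that factor has mean zero over $\zeta_h$. Thus, among sets $V$ of size at most $r$, only subsets of $\mathrm{cl}(I)$ contribute. Expanding $w_U$ gives
$$\lambda(f)=\mathbb E[fw_U]\qquad\text{whenever }\mathrm{cl}(I)\subseteq U\text{ and }|U|\le r.\tag{4}$$

(a) Take $I=U=\emptyset$ in (4). For the bound, use $|\psi_p|\le d^d$ and $(1+d^d)^N\le K$.

(b) If $\zeta$ does not house $p$, then $1+\psi_p(\zeta)=0$.

(c) Let $U$ witness that the set is null, and let $f$ depend only on $I$, where $|I|\le r/2$. Apply (4) with $U\cup\mathrm{cl}(I)$.

(d) Let $E$ depend only on $I$, where $|I|\le t$, and put $U=\mathrm{cl}(I)$. Since $|U|\le t\le r/2$ and $E$ is non-null, some $\zeta^0\in E$ has $w_U(\zeta^0)\ne0$. Let $I^+=I\cup\Gamma(U)$. Let $E^+\subseteq E$ be the set of all $\zeta$ that agree with $\zeta^0$ on $I^+$.

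The set $V=\mathrm{cl}(I^+)$ contains $U$. Every $h\in\partial V$ lies in $I$ or in $\Gamma(U)$, and in the second case $h\in\partial U\subseteq I$. So $V$ is $I$-enclosed, and therefore $V=U$.

Now (4) gives $\lambda(\mathbf 1_{E^+})=w_U(\zeta^0)\Pr[E^+]$. The first factor is a nonzero integer, and the second is at least $d^{-\ell}\ge1/K$. ∎

## 4. Averaging one table at a time

### 4.1 The probability space

A *mask* is a random set of cells that contains each cell independently with probability $\alpha$. Let $\omega=(a,\sigma,\sigma')$, where $a$ is a uniform filling and $\sigma,\sigma'$ are masks, all independent. So each cell carries a value and two mask bits. Write $\omega_i$ for the part of $\omega$ in table $i$. The *view* through $\sigma$ is the pair $(\sigma,a_\sigma)$, where $a_\sigma$ is the restriction of $a$ to $\sigma$.

Let $\mathsf E_i$ denote averaging over $\omega_i$. For $b\in\Sigma_i$, the operator $\mathsf E_i^b$ sets the pointed cell of table $i$ to $(v_i(b),1,1)$ and averages over the other cells of that table. Put
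$$\mathsf E^z=\mathsf E_\ell^{z_\ell}\cdots\mathsf E_1^{z_1}.$$
The operators $\mathsf E_i^b$ and $\mathsf E^z$ depend on $x$. Under $\mathsf E^z$, the variables $a,\sigma,\sigma'$ are still independent. The filling is conditioned to have state $z$, and each mask is conditioned to contain all $\ell$ pointed cells.

For a function $f(x,\omega)$, write $\|f\|=(\mathbb E_x\mathbb E_\omega f^2)^{1/2}$. Here $x$ is uniform and $\omega$ has its unconditioned distribution.

Call $f$ *$i$-adapted* if it depends only on $x_1,\dots,x_i$ and $\omega_{i+1},\dots,\omega_\ell$. Both $\mathsf E_i$ and $\mathsf E_i^b$ map $(i-1)$-adapted functions to $i$-adapted ones.

Set $\rho_p=m^{-23}$ for pigeons and $\rho_h=m^{-3}$ for holes. Since $|\Sigma_p|\le m^{21}$, $|\Sigma_h|\le m$ and $\alpha\ge1/m$, every $i$ satisfies
$$\frac{|\Sigma_i|}{\alpha^2m_i}\le\rho_i^4,\qquad 5\rho_i|\Sigma_i|\le\frac1m.\tag{5}$$

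**Lemma 5.** *Let $\Delta_if=\max_{b\in\Sigma_i}|\mathsf E_i^bf-\mathsf E_if|$. If $f$ is $(i-1)$-adapted, then $\|\Delta_if\|\le\rho_i^2\|f\|$.*

*Proof.* Fix $x_1,\dots,x_{i-1}$ and $\omega_{i+1},\dots,\omega_\ell$. Then $f$ is a function of the independent cells $\xi_1,\dots,\xi_{m_i}$ of table $i$. Put $f_c(\xi)=\mathbb E[f\mid\xi_c=\xi]-\mathsf E_if$. The functions $f_c(\xi_c)$ are projections of $f$ onto mutually orthogonal subspaces, so $\sum_c\mathbb Ef_c(\xi_c)^2\le\mathsf E_i[f^2]$.

Both mask bits of a cell equal $1$ with probability $\alpha^2$. Hence, for uniform $(c,v)\in[m_i]\times\Lambda_i$,
$$\mathbb E_{c,v}\,f_c(v,1,1)^2\le\frac{\mathsf E_i[f^2]}{\alpha^2m_i}.$$

If $x_i$ and $b\in\Sigma_i$ are independent and uniform, then $(c_i,v_i(b))$ is uniform on $[m_i]\times\Lambda_i$. For a pigeon this holds because $v_p(b)=b$, and for a hole because $y_h$ is uniform. Also $\mathsf E_i^bf-\mathsf E_if=f_{c_i}(v_i(b),1,1)$. Bounding the maximum over $b$ by a sum gives
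$$\mathbb E_{x_i}(\Delta_if)^2\le\frac{|\Sigma_i|}{\alpha^2m_i}\,\mathsf E_i[f^2].$$
Apply (5) and average over the fixed variables. ∎

### 4.2 Decomposition into subcubes

A *pattern* is an element $C\in\prod_i(\Sigma_i\cup\{*\})$. Its *support* is $\{i:C_i\ne *\}$, and its *width* $|C|$ is the size of its support. We write $z\in C$ if $z$ agrees with $C$ on the support. Every $z$ lies in exactly $2^\ell$ patterns. Grouping patterns by support and using (5), we get
$$\sum_{|C|\ge t}\ \prod_{i:\,C_i\ne *}5\rho_i\le2^\ell m^{-t}\qquad(t\ge0).\tag{6}$$

**Lemma 6.** *Let $Z(\omega)\ge0$ be a function that does not depend on $x$. There are coefficients $\beta_C(x)\ge0$ and $i$-adapted functions $\theta_{C,i}^b$ with values in $[0,1]$, for $b\in\Sigma_i$, such that the weights $\Theta_C^z=\prod_i\theta_{C,i}^{z_i}$ have the following properties.*

(a) *$\sum_C\Theta_C^z=1$, and $\Theta_C^z=0$ unless $z\in C$.*

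(b) *$\mathsf E^z[Z\Theta_C^z]=\beta_C$ for every $z\in C$. In particular, $\mathsf E^zZ=\sum_{C\ni z}\beta_C$.*

(c) *$\sum_{|C|\ge t}\mathbb E_x\beta_C\le2^\ell m^{-t}\|Z\|$ for every $t\ge0$.*

(d) *If $C_i=*$, there is an $i$-adapted $\{0,1\}$-valued function $\chi_{C,i}$ with $|\theta_{C,i}^b-\chi_{C,i}|\le2\rho_i$ for every $b$.*

(e) *If $Z$ depends only on the view through $\sigma$, then for fixed $x$ so does each $\Theta_C^z$.*

*Proof.* We define a nonnegative $i$-adapted function $Z_{C_1\dots C_i}$ for each prefix of a pattern, starting from $Z$ for the empty prefix. Given $f=Z_{C_1\dots C_{i-1}}$, put
$$\bar f=\mathsf E_if,\qquad f^b=\mathsf E_i^bf,\qquad \chi=\mathbf 1[\bar f>0\text{ and }\Delta_if\le\rho_i\bar f],\qquad f^*=(1-\rho_i)\chi\bar f.$$
Then $0\le f^*\le f^b$ for all $b$. Let $\phi^b=f^*/f^b$ where $\chi=1$, and $\phi^b=0$ elsewhere. There are two cases.

- If $C_i=*$, set $Z_{C_1\dots C_i}=f^*$ and $\theta_{C,i}^b=\phi^b$.
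- If $C_i\in\Sigma_i$, set $Z_{C_1\dots C_i}=f^{C_i}-f^*$ and $\theta_{C,i}^b=\mathbf 1[b=C_i](1-\phi^b)$.

The function $\theta_{C,i}^b$ depends on $C$ only through $C_1,\dots,C_i$, and its sum over the choices of $C_i$ is $1$. This gives (a).

The functions $\theta_{C,j}^b$ with $j\ge i$ do not depend on $\omega_i$. Therefore
$$\mathsf E^z[Z\Theta_C^z]=(\theta_{C,\ell}^{z_\ell}\mathsf E_\ell^{z_\ell})\cdots(\theta_{C,1}^{z_1}\mathsf E_1^{z_1})Z.\tag{7}$$
If $C_i\in\{*,b\}$, then $\theta_{C,i}^bf^b=Z_{C_1\dots C_i}$. So (b) holds with $\beta_C=Z_{C_1\dots C_\ell}$.

For (c), first note that $\|f^*\|\le\|f\|$. Where $\chi=1$, we have $f^b-f^*\le2\rho_i\bar f$. Where $\chi=0$, we have $\bar f\le\Delta_if/\rho_i$, and so $f^b\le2\Delta_if/\rho_i$. Lemma 5 now gives
$$\|f^b-f^*\|\le2\rho_i\|f\|+2\|\Delta_if\|/\rho_i\le4\rho_i\|f\|.$$
Hence $\mathbb E_x\beta_C\le\|\beta_C\|\le\|Z\|\prod_{i:C_i\ne *}4\rho_i$, and (c) follows from (6).

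Where $\chi=1$, we have $1\ge\phi^b\ge(1-\rho_i)/(1+\rho_i)\ge1-2\rho_i$. This gives (d) with $\chi_{C,i}=\chi$.

Finally, $\mathsf E_i$, $\mathsf E_i^b$ and pointwise operations all preserve the property of depending on $\omega$ only through the view. This gives (e). ∎

The next lemma shows that averages remain close to low-degree functions of $z$ after multiplication by two such weights, although the weights depend on $x$.

**Lemma 7.** *Let $\Theta$ and $\Theta'$ come from two applications of Lemma 6. Let $C,C'$ be patterns, and let $f(\omega)$ not depend on $x$. There are real coefficients $\gamma_D(x)$, indexed by patterns $D$, such that for all $x$ and $z$,*
$$\mathsf E^z[f\,\Theta_C^z\,\Theta_{C'}^{\prime z}]=\mathbf 1[z\in C]\,\mathbf 1[z\in C']\sum_{D\ni z}\gamma_D .$$
*Moreover, $\sum_{|D|\ge t}\mathbb E_x|\gamma_D|\le4^\ell m^{-t}\|f\|$ for every $t\ge0$.*

*Proof.* The left side vanishes unless $z$ lies in both patterns. If no such $z$ exists, take all $\gamma_D=0$. Otherwise let $I$ be the union of the two supports. For $i\in I$, let $b_i$ be the value that the patterns force on $z_i$.

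As in (7), the left side equals $\mathsf T_\ell^{z_\ell}\cdots\mathsf T_1^{z_1}f$, where $\mathsf T_i^b=\theta_{C,i}^b\theta_{C',i}^{\prime b}\mathsf E_i^b$. Define linear operators as follows.

- For $i\in I$, put $\mathsf R_i^*=\mathsf T_i^{b_i}$, and $\mathsf R_i^b=0$ for all $b$.
- For $i\notin I$, put $\mathsf R_i^*=\chi_{C,i}\chi'_{C',i}\mathsf E_i$ and $\mathsf R_i^b=\mathsf T_i^b-\mathsf R_i^*$.

For $z$ in both patterns, $\mathsf T_i^{z_i}=\mathsf R_i^*+\mathsf R_i^{z_i}$. Expanding the product proves the identity with $\gamma_D=\mathsf R_\ell^{D_\ell}\cdots\mathsf R_1^{D_1}f$.

Each operator with index $i$ maps an $(i-1)$-adapted function $u$ to an $i$-adapted function. Pointwise we have $|\mathsf R_i^*u|\le|\mathsf E_iu|+\Delta_iu$. By Lemma 6(d) we also have $|\mathsf R_i^bu|\le\Delta_iu+4\rho_i|\mathsf E_iu|$. So Lemma 5 gives
$$\|\mathsf R_i^*u\|\le2\|u\|,\qquad\|\mathsf R_i^bu\|\le5\rho_i\|u\|.$$
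Thus $\mathbb E_x|\gamma_D|\le2^\ell\|f\|\prod_{i:D_i\ne *}5\rho_i$. Apply (6). ∎

## 5. An inequality for sparse masks

**Lemma 8.** *Let $a$ be uniform on a finite product of sets, each of size at most $q$. Let $\sigma$, independent of $a$, contain each coordinate independently with probability $\alpha$. Suppose that $0<s\le1$ and $16\alpha q^s\le1$. If $u(a)\ge0$ has mean $1$ and $Q(\sigma,a_\sigma)\in[0,1]$, then*
$$\mathbb E[uQ]\le\|u\|_\infty^{s/8}\,(\mathbb EQ)^{s/2}.$$

*Proof.* Put $\tau=s/8$ and $\mathsf Nu=\mathbb E[u\mid\sigma,a_\sigma]$. We first show that every $u\ge0$ satisfies
$$\|\mathsf Nu\|_{1+s}\le\|u\|_{1+\tau}.\tag{8}$$

Consider a single coordinate, and normalise so that $\mathbb Eu=1$. Then $0\le u\le q$. Let $\varphi_s(y)=y^{1+s}-1-(1+s)(y-1)$. The function $\varphi_\tau-\alpha\varphi_s$ and its derivative vanish at $y=1$. On $(0,q]$ its second derivative is
$$y^{\tau-1}\bigl(\tau(1+\tau)-\alpha s(1+s)y^{s-\tau}\bigr)\ge y^{\tau-1}(s/8-2\alpha sq^s)\ge0.$$
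So the function is nonnegative on $[0,q]$, and
$$\mathbb E(\mathsf Nu)^{1+s}=1+\alpha\,\mathbb E\varphi_s(u)\le1+\mathbb E\varphi_\tau(u)=\mathbb Eu^{1+\tau}.$$
Since $\mathbb Eu^{1+\tau}\ge1$ and $s\ge\tau$, this proves (8) for one coordinate.

The general case follows by the standard tensorisation of hypercontractive inequalities. Split the coordinates into two groups, with values $a^1,a^2$, views $y^1,y^2$, and operators $\mathsf N_1,\mathsf N_2$. Induction, Minkowski's integral inequality, and induction again give
$$\|\mathsf N_1\mathsf N_2u\|_{1+s}\le\Bigl\|\,\|\mathsf N_2u\|_{L^{1+\tau}(a^1)}\Bigr\|_{L^{1+s}(y^2)}\le\Bigl\|\,\|\mathsf N_2u\|_{L^{1+s}(y^2)}\Bigr\|_{L^{1+\tau}(a^1)}\le\|u\|_{1+\tau}.$$

Finally, Hölder's inequality and (8) give
$$\mathbb E[uQ]=\mathbb E[(\mathsf Nu)Q]\le\|u\|_{1+\tau}(\mathbb EQ)^{s/(1+s)}\le\|u\|_\infty^{\tau}(\mathbb EQ)^{s/2}.\qquad∎$$

## 6. Proof of Theorem 3

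Suppose that a monotone circuit with $W\le\varepsilon^{-1/4}$ nodes accepts all $\pi_a$ and rejects all $Y_x$. Let $o$ be its output node.

### 6.1 Discarding exceptional fillings

Given a set $A$ of fillings and a node $g$, put
$$A_g=\{a\in A:g(\pi_a)=1\},\qquad \delta_g(\sigma,a)=\Pr_{a'}[a'\in A_g\mid a'_\sigma=a_\sigma],$$
where $a'$ is uniform over all fillings.

**Lemma 9.** *There is a set $A$ with $\Pr[a\notin A]\le\varepsilon^{1/4}$ such that*
$$\Pr_\sigma[\delta_g(\sigma,a)<\varepsilon]\le\varepsilon^{1/2}\qquad\text{for every node $g$ and every }a\in A_g.\tag{9}$$

*Proof.* Start with all fillings. While some pair $(g,a)$ violates (9), delete $a$ from $A$ and blame $g$. Say that $\sigma$ *witnesses* this deletion if $\delta_g(\sigma,a)<\varepsilon$ just before it.

Fix $g$ and $\sigma$, and partition the fillings into classes according to $a_\sigma$. In one class, consider the deletions that are blamed on $g$ and witnessed by $\sigma$. Just before the first of them, all the fillings concerned lie in $A_g$, which then occupies less than an $\varepsilon$ fraction of the class. So these deletions have total measure at most $\varepsilon$ over all classes.

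A random $\sigma$ witnesses any given deletion with probability more than $\varepsilon^{1/2}$. Hence the fillings blamed on $g$ have measure at most $\varepsilon^{1/2}$. Sum over the $W$ nodes. ∎

Fix this $A$, and define
$$Z_g=\mathbf 1[\delta_g(\sigma,a)\ge\varepsilon],\qquad F_g=\mathbf 1_{A_g}(a)\,Z_g/\delta_g(\sigma,a),$$
with $F_g=0$ where $Z_g=0$. These functions do not depend on $x$, and $0\le F_g\le1/\varepsilon$.

Apply Lemma 6 to $Z_g$, obtaining $\beta_{g,C}$ and $\Theta_{g,C}^z$. Let $Z'_g$ and $\Theta_{g,C}^{\prime z}$ be the same functions with $\sigma'$ in place of $\sigma$. By the symmetry between the masks, they satisfy Lemma 6 with the same coefficients $\beta_{g,C}$.

Under $\mathsf E^z$ all pointed cells lie in $\sigma$. Given the view through $\sigma$, the values outside $\sigma$ are therefore uniform, so the conditional mean of $F_g$ is $Z_g$. By Lemma 6(b) and (e),
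$$\mathsf E^z[F_g\Theta_{g,C}^z]=\beta_{g,C}\qquad(z\in C).\tag{10}$$

### 6.2 Choosing the negative input

A *cover* is a triple of nodes $(g,g_1,g_2)$ with $A_g\subseteq A_{g_1}\cup A_{g_2}$. We allow $g_1=g_2$. For a cover, put $B_1=A_{g_1}$ and $B_2=A_{g_2}\setminus A_{g_1}$.

For each cover, each $j\in\{1,2\}$, and each pair of patterns $C,C'$ of width at most $k$, apply Lemma 7 to
$$\mathsf E^z\bigl[F_g\mathbf 1_{B_j}\,\Theta_{g,C}^z\,\Theta_{g_j,C'}^{\prime z}\bigr].\tag{11}$$
Let $\mathrm{Tail}(x)$ be the sum of $\sum_{|D|\ge50k}|\gamma_D(x)|$ over all these applications.

**Lemma 10.** *Some pointer $x$ satisfies all of the following.*

- **(X1)** *$\beta_{g,C}<\varepsilon$ for every node $g$ and every pattern $C$ with $|C|>k$.*
- **(X2)** *$\mathsf E^z[1-Z_o]\le K^{-2}$ for every $z$.*
- **(X3)** *$\mathrm{Tail}(x)\le\varepsilon^2$.*

*Proof.* Choose $x$ uniformly. We bound each failure probability using Markov's inequality and (2). Recall that $m^{-k}=\varepsilon^2$.

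By Lemma 6(c), the coefficients in (X1) have expected sum at most $W2^\ell\varepsilon^2$. So (X1) fails with probability at most $K\varepsilon^{3/4}\le K^{-4}$.

Since $A_o=A$, we have $\mathbb E[1-\delta_o]\le\varepsilon^{1/4}$. Where $Z_o=0$, we have $1-\delta_o\ge1/2$. Hence $\|1-Z_o\|\le2\varepsilon^{1/8}$. Applying Lemma 6(b) and (c) to $1-Z_o$ with $t=0$ gives
$$\mathbb E_x\max_z\mathsf E^z[1-Z_o]\le2^{\ell+1}\varepsilon^{1/8}\le2K^{-4}.$$
So (X2) fails with probability at most $2K^{-2}$.

There are at most $W^3$ covers and at most $2^\ell m^{21k}$ patterns of width at most $k$. By Lemma 7,
$$\mathbb E_x\mathrm{Tail}(x)\le2W^3\,(2^\ell m^{21k})^2\,4^\ell m^{-50k}\varepsilon^{-1}\le2K^2\varepsilon^{14}.$$
So (X3) fails with probability at most $2K^{-3}$. The three failure probabilities sum to less than $1$. ∎

Fix such an $x$ for the rest of the proof.

### 6.3 Live nodes

For a pattern $C$, let $\widehat C=\{\zeta\in\mathcal Z:z(\zeta)\in C\}$. This set is a $d|C|$-junta.

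Call $C$ *heavy* for $g$ if $\beta_{g,C}\ge\varepsilon$, and *light* otherwise. By (X1), heavy patterns have width at most $k$. A node $g$ is **live** if it has a heavy pattern $C$ such that $\widehat C$ is not null.

**Lemma 11.** *The output node is live.*

*Proof.* By Lemma 6(b) and (X2), we have an identity of functions on $\mathcal Z$:
$$1=\sum_{C\text{ heavy for }o}\beta_{o,C}\mathbf 1_{\widehat C}+e,\qquad\|e\|_\infty\le K^{-2}+2^\ell\varepsilon.$$
If $o$ is not live, then $\lambda$ vanishes on every term of the sum, by Lemma 4(c). Lemma 4(a) then gives $1=\lambda(e)\le K^{-1}+K^2\varepsilon<1$, a contradiction. ∎

**Lemma 12.** *An input node $g$ with $g(Y_x)=0$ is not live.*

*Proof.* If $g$ is the constant $0$, then $Z_g=0$ and all its coefficients vanish. Otherwise $g$ is the variable of an edge from some $(p,c_p)$ to a vertex outside $T_x$.

Let $\zeta$ house $p$, and put $z=z(\zeta)$. Under $\mathsf E^z$, every filling $a'$ with $a'_\sigma=a_\sigma$ has state $z$. By (3), no such $a'$ lies in $A_g$. Thus $\mathsf E^zZ_g=0$, and $\beta_{g,C}=0$ for every $C\ni z$.

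Consequently, if $C$ is heavy for $g$, then no element of $\widehat C$ houses $p$. By Lemma 4(b), $\widehat C$ is null. ∎

**Lemma 13.** *If $(g,g_1,g_2)$ is a cover and $g$ is live, then $g_1$ or $g_2$ is live.*

*Proof.* Let $C$ witness that $g$ is live, and put $\beta=\beta_{g,C}\ge\varepsilon$. For any pattern $C'$, write $P_{j,C'}(z)$ for the quantity (11). The function $F_g$ vanishes unless $a$ lies in the disjoint union $B_1\cup B_2$. So (10) and Lemma 6(a) give
$$\beta=\sum_{j=1}^2\sum_{C'}P_{j,C'}(z)\qquad(z\in C).\tag{12}$$

*Step 1: light patterns contribute little at every point.* Fix $z\in C$ and $j$, and work in the probability space of $\mathsf E^z$. Define
$$u(a)=\beta^{-1}\,\mathsf E^z[F_g\Theta_{g,C}^z\mid a],\qquad Q=Z'_{g_j}\sum_{C'\text{ light for }g_j}\Theta_{g_j,C'}^{\prime z}.$$
By (10), $u$ has mean $1$. Also $0\le u\le\varepsilon^{-2}$. By Lemma 6, $Q$ takes values in $[0,1]$, depends only on the view through $\sigma'$, and has mean at most $2^\ell\varepsilon$.

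The function $F_g\Theta_{g,C}^z$ does not depend on $\sigma'$, and the primed functions do not depend on $\sigma$. Averaging first over $\sigma$, and then splitting according to the value of $Z'_{g_j}$, gives
$$\sum_{C'\text{ light for }g_j}P_{j,C'}(z)\le\beta\,\mathsf E^z\bigl[u\,\mathbf 1_{A_{g_j}}(1-Z'_{g_j})\bigr]+\beta\,\mathsf E^z[uQ].$$

Here $\sigma'$ is conditioned on an event of probability $\alpha^\ell$. The bound (9) holds for every $a\in A_{g_j}$, so the first expectation is at most $\alpha^{-\ell}\varepsilon^{1/2}\le\varepsilon^{1/4}$.

For the second expectation, apply Lemma 8 to the cells that are not pointed. Their values are uniform, and each lies in $\sigma'$ independently with probability $\alpha$. This gives
$$\mathsf E^z[uQ]\le(\varepsilon^{-2})^{s/8}(2^\ell\varepsilon)^{s/2}\le K\varepsilon^{s/4}.$$

By (2), each of the two expectations is at most $K^{-4}$. So for every $z\in C$, the light patterns contribute at most $4\beta K^{-4}$ to (12), counting both values of $j$.

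*Step 2: some heavy pattern is non-null.* Suppose that neither $g_1$ nor $g_2$ is live. Then each pattern $C'$ that is heavy for $g_j$ has width at most $k$, and $\widehat{C'}$ is null.

By Lemma 4(d), there is a $(d+1)dk$-junta $E^+\subseteq\widehat C$ with $|\lambda(\mathbf 1_{E^+})|\ge1/K$. Substitute $z=z(\zeta)$ in (12), multiply by $\mathbf 1_{E^+}$, and expand the heavy terms using Lemma 7. This gives an identity on $\mathcal Z$:
$$\beta\,\mathbf 1_{E^+}=\sum_{j=1}^2\ \sum_{C'\text{ heavy for }g_j}\ \sum_{|D|<50k}\gamma_D^{\,j,C'}\,\mathbf 1_{E^+}\mathbf 1_{\widehat{C'}}\mathbf 1_{\widehat D}\ +\ e.$$
The error $e$ collects the light patterns and the terms with $|D|\ge50k$. By Step 1, (X3) and $\beta\ge\varepsilon$,
$$\|e\|_\infty\le4\beta K^{-4}+\varepsilon^2\le5\beta K^{-4}.$$

Each term of the triple sum vanishes outside a null set. It depends on at most
$$(d+1)dk+dk+50dk\le53d^2k\le r/2$$
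coordinates. By Lemma 4(c), $\lambda$ vanishes on it. Therefore
$$\beta/K\le|\lambda(\beta\mathbf 1_{E^+})|=|\lambda(e)|\le5\beta K^{-3}.$$
This is impossible, since $K\ge8$. ∎

### 6.4 Walking down the circuit

The output is live by Lemma 11, and it rejects $Y_x$. Let $g$ be any live gate that rejects $Y_x$, with children $g_1,g_2$.

- If $g=g_1\vee g_2$, then both children reject $Y_x$, and $(g,g_1,g_2)$ is a cover. By Lemma 13, one child is live.
- If $g=g_1\wedge g_2$, then some child $g_j$ rejects $Y_x$, and $(g,g_j,g_j)$ is a cover. By Lemma 13, $g_j$ is live.

In both cases some child is live and rejects $Y_x$. Continuing downward, we reach a live input node that rejects $Y_x$, contradicting Lemma 12. This proves Theorem 3, and with it Theorem 1. ∎
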